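\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\Var}{\operatorname{Var}}

\title{KPZ universality for asymmetric exclusion with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the stationary exclusion process on $\ZZ$ at density $1/2$, with a jump rate $p$ of non-zero mean. We impose a regularity condition which holds for all power laws and for all rates with finite variance. We prove that the height function converges to the KPZ fixed point if and only if $\sum_{|z|\ge\ell}p(z)=o(\ell^{-3/2})$. For rates proportional to $|z|^{-1-\gamma}$ on each half-line this means $\gamma>3/2$, which includes the infinite variance range $3/2<\gamma\le2$. No integrability or weak asymmetry is assumed. The proof traps the process, in the convex order, between two nearest-neighbour processes with the same scaling limit.
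\end{abstract}

\tableofcontents

\section{Introduction}

The large-scale behaviour of an interacting particle system is expected to depend on very few features of its microscopic rules. The exclusion process is the usual place to test this belief. Particles on $\ZZ$ attempt jumps of size $z$ at rate $p(z)$, and an attempt succeeds when the target site is empty. One asks which features of $p$ can still be seen on large scales.

For symmetric $p$, the tail decides. A finite variance leads to the heat equation. If $p(z)$ is proportional to $|z|^{-1-\gamma}$ with $\gamma<2$, one obtains a fractional heat equation on the super-diffusive time scale $N^\gamma$ \cite{J}. Bernardin, Cardoso, Gon\c calves and Scotta \cite{BCGS}, continuing \cite{BJ}, determined what this equation becomes in the presence of reservoirs. They also point to the asymmetric heavy-tailed case, where much less is known.

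A drift brings in a second source of super-diffusion.The density then solves the Burgers equation when $\gamma>1$ \cite{SS}, and the nonlinearity of that equation is expected to produce Kardar--Parisi--Zhang (KPZ) fluctuations on the time scale $N^{3/2}$. The faster of the two mechanisms should prevail. Bernardin, Gon\c calves and Sethuraman \cite{BGS} found a change in the behaviour of occupation times at $\gamma=3/2$, and conjectured that the KPZ exponents hold beyond this value. Gon\c calves and Jara \cite{GJ} then described the stationary fluctuations for $\gamma\le3/2$. For $\gamma>3/2$, the scaling limits that we know of concern a weak asymmetry, see for instance \cite{S,CZ}.

The obstacle is that the KPZ limit has mostly been reached through exact formulas. The limiting process, called the KPZ fixed point, was constructed by Matetski, Quastel and Remenik \cite{MQR} from the totally asymmetric simple exclusion process (TASEP). Convergence is also known for the partially asymmetric nearest-neighbour process (ASEP) \cite{A,ACH}. No such formulas are available once particles can jump over one another. For finite range, Quastel and Valk\'o \cite{QV} obtained the KPZ exponent of the diffusivity in the sense of Laplace transforms. Quastel and Sarkar \cite{QS} compared finite range processes with TASEP through Duhamel's formula and the sector condition of \cite{V}, and stated convergence to the fixed point for a class of random initial data. To our knowledge a gap was later found in that argument, which as it stands covers rates that approach those of TASEP as the scale grows; see also \cite{DZ}. No result of \cite{QS} is used here. In any case, the comparison made there needs a finite variance.

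The aim of this work is to identify the domain of attraction of the stationary KPZ fixed point. We prove convergence for every fixed rate $p$ with finite variance and non-zero mean whose support generates $\ZZ$, and for the power laws in the whole range $\gamma>3/2$. We also show that our tail condition is necessary. The resulting picture for power laws is the following.

\begin{center}
\medskip
\begin{tabular}{c|c|l}
Tail exponent & Time scale & Stationary fluctuations\\ \hline
$1<\gamma<3/2$ & $N^\gamma$ & fractional Ornstein--Uhlenbeck process \cite{GJ}\\
$\gamma=3/2$ & $N^{3/2}$ & fractional Burgers equation, along subsequences \cite{GJ}\\
$\gamma>3/2$ & $N^{3/2}$ & KPZ fixed point (Theorem \ref{thm:main})
\end{tabular}
\medskip
\end{center}

The main difficulty is that the difference between our generator and that of TASEP is not small. Estimated in absolute value, its contribution has at best the same order as the fluctuations themselves. We use its sign instead. When $p(z)$ decreases with $|z|$ on each half-line, the dynamics preserves the order of height functions. An identity on three sites then shows that the height is more spread out than for TASEP. For a bound in the other direction we compare with an ASEP of very large viscosity. The viscous term is large but has a favourable sign, and the rest is negligible under the tail condition. This ASEP approximates the KPZ equation, whose long-time limit agrees with that of TASEP, so the two bounds meet. Finally, the monotonicity of $p$ is removed by analytic continuation in the rates.

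The use of Duhamel's formula against an integrable reference process comes from \cite{QS}. Interpolation between order-preserving semigroups is a classical way to prove correlation inequalities, see \cite{HP}. Our passage from one-point to joint laws is modelled on Newman's inequality for associated random variables \cite{N}.

The paper is organized as follows. Section \ref{sec:results} defines the model, lists the results on nearest-neighbour processes that we quote, and states our theorems. Section \ref{sec:proof} proves the comparison inequalities and the convergence for monotone rates. Section \ref{sec:general} treats general rates and the necessity of the tail condition. Section \ref{sec:tech} contains the technical lemmas.

\section{Statement of results}\label{sec:results}

\subsection{The model}
A \emph{kernel} is a function $p:\ZZ\to[0,\infty)$ with $p(0)=0$ and $\sum_z|z|p(z)<\infty$. Unless otherwise stated, we assume that the support of $p$ generates $\ZZ$ and that
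\[
\sum_z z\,p(z)=1 .
\]
Any non-zero mean is reduced to this one by a reflection and a change of time.

Let $\cH$ be the set of functions $h:\ZZ\to\ZZ$ with $h(0)$ even and increments $\pm1$, ordered pointwise. The occupation variables $\eta(x)\in\{0,1\}$ are defined by
\[
2\eta(x)-1=h(x)-h(x-1).
\]
For $a<b$, the exchange of $\eta(a)$ and $\eta(b)$ acts on heights by
\[
\sigma^{a,b}h=\sigma^{b,a}h=h+2\big(\eta(b)-\eta(a)\big)\mathbf 1_{[a,b-1]}.
\]
Thus a jump to the right lowers the height and a jump to the left raises it. The generator is $L_p=\sum_zp(z)A_z$, where
\begin{equation}\label{eq:gen}
A_zf(h)=\sum_x\eta(x)\big(1-\eta(x+z)\big)\big[f(\sigma^{x,x+z}h)-f(h)\big].
\end{equation}
We write $\EE_p$ for the expectation when $h_0(0)=0$ and the $\eta_0(x)$ are independent Bernoulli variables of parameter $1/2$. This product law is invariant. The net current through the bond $(0,1)$ is $J_t=-h_t(0)/2$, and $\bar h_t(x)=h_t(x)+t/2$ has mean zero. We set
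\[
W_p(t)=\Var_p h_t(0),\qquad
\fh^\eps(t,u)=\eps^{1/2}\,\bar h_{2\eps^{-3/2}t}\big(\lfloor 2u/\eps\rfloor\big).
\]
We denote by $X_t$ the position of a second class particle started at the origin. By the basic coupling,
\begin{equation}\label{eq:second}
\EE_p\big[(2\eta_t(x)-1)(2\eta_0(0)-1)\big]=\mathbb P_p(X_t=x).
\end{equation}

\begin{definition}
A kernel $p$ is \emph{monotone} if $p(\ell)\ge p(\ell+1)$ and $p(-\ell)\ge p(-\ell-1)$ for all $\ell\ge1$. It is \emph{regular} if $\sum_zz^2|p(z)-p^\circ(z)|<\infty$ for some monotone kernel $p^\circ$, of arbitrary mean and support.
\end{definition}

Every kernel with finite variance is regular, as one sees by taking $p^\circ=0$. So is every kernel which is monotone outside a finite set.

\subsection{Nearest-neighbour processes and the KPZ fixed point}
For $\nu\ge0$ let
\[
L^\nu=A_1+\nu(A_1+A_{-1}),
\]
and write $\EE^\nu$ and $W^\nu$ for the corresponding expectation and variance. The case $\nu=0$ is TASEP. Let $\fh(t,u)$ be the KPZ fixed point started from a two-sided Brownian motion with variance $2|u|$. Let $H$ be the Hopf--Cole solution of
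$\partial_TH=\frac12\partial_X^2H+\frac12(\partial_XH)^2+\xi$,
where $\xi$ is space-time white noise, started from a standard two-sided Brownian motion. For $\delta>0$ put
\[
\fh_\delta(t,u)=2\delta\Big[H\Big(\frac{t}{4\delta^3},\frac{u}{2\delta^2}\Big)+\frac{t}{96\delta^3}\Big].
\]
We use the following published results.

\begin{enumerate}
\item[(K1)] Under $\EE^0$, the finite-dimensional distributions of $\fh^\eps$ converge to those of $\fh$ as $\eps\to0$ \cite{MQR}. The one-point laws of $\fh$ are the Baik--Rains distributions \cite{BR,FS}.
\item[(K2)] Fix $\delta,t>0$ and $u\in\RR$. Under $\EE^\nu$ with $\nu=\delta\eps^{-1/2}$, the variable $\fh^\eps(t,u)$ converges in law to $\fh_\delta(t,u)$ as $\eps\to0$ \cite{BG}.
\item[(K3)] As $\delta\to0$, the variable $\fh_\delta(t,u)$ converges in law to $\fh(t,u)$ \cite{BCFV}.
\item[(K4)] There are constants $c_0,C$ such that $W^\nu(t)\le Ct^{2/3}$ whenever $\nu\ge c_0$ and $t\ge c_0\nu^3$. This is the first moment bound of \cite{BQS} for the weakly asymmetric second class particle, combined with the identity $W^\nu(t)=\EE^\nu|X_t|$.
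\item[(K5)] For TASEP, $\EE^0[X_t^2]\le Ct^{4/3}$ for $t\ge1$ \cite{BS}. Moreover $2^{-1/3}t^{-2/3}X_t$ converges in law to the Pr\"ahofer--Spohn distribution \cite{PS,BFP}.
\end{enumerate}

\subsection{Scaling limit}
Our tail condition is
\begin{equation}\label{eq:tail}
\lim_{\ell\to\infty}\ \ell^{3/2}\sum_{|z|\ge\ell}p(z)=0 .
\end{equation}

\begin{thm}[KPZ universality]\label{thm:main}
If $p$ is regular and satisfies \eqref{eq:tail}, then under $\EE_p$ the finite-dimensional distributions of $\{\fh^\eps(t,u):t\ge0,\ u\in\RR\}$ converge to those of $\fh$ as $\eps\to0$.

Conversely, if this convergence holds for a kernel $p$, regular or not, then $p$ satisfies \eqref{eq:tail}.
\end{thm}

\begin{cor}\label{cor}
Let $p$ be regular and satisfy \eqref{eq:tail}. Then, as $t\to\infty$:
\begin{enumerate}
\item[i)] $2^{4/3}t^{-1/3}(t/4-J_t)$ converges in law to the Baik--Rains variable $\fh(1,0)$;
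\item[ii)] $2^{-1/3}t^{-2/3}X_t$ converges in law to the Pr\"ahofer--Spohn distribution;
\item[iii)] if $p$ is monotone, $t^{-2/3}\Var_pJ_t$ stays bounded away from $0$ and $\infty$.
\end{enumerate}
\end{cor}

These results rest on two inequalities which hold at all times and need no tail condition.

\begin{thm}[Comparison]\label{thm:comp}
Let $p$ be monotone.
\begin{enumerate}
\item[i)] Let $\Phi\in C^2(\RR^{n+1})$ have bounded second derivatives and be unchanged when the same constant is added to all its arguments. Assume that $\partial_i\partial_j\Phi\ge0$ for $i\ne j$. Then, for $0=t_0\le\dots\le t_n$ and $x_0,\dots,x_n\in\ZZ$,
\[
\EE_p\,\Phi\big(\bar h_{t_0}(x_0),\dots,\bar h_{t_n}(x_n)\big)\le
\EE^0\,\Phi\big(\bar h_{t_0}(x_0),\dots,\bar h_{t_n}(x_n)\big).
\]
\item[ii)] Let $\Psi\in C^2(\RR)$ satisfy $0\le\Psi''\le K$. Then, for $\nu,t>0$ and $x\in\ZZ$,
\[
\EE^0\Psi\big(\bar h_t(x)\big)\le\EE_p\Psi\big(\bar h_t(x)\big)\le\EE^\nu\Psi\big(\bar h_t(x)\big)+K\sqrt{W_p(t)\,R^\nu(t)},
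\]
where
\[
R^\nu(t)=\sum_zp(z)\min\Big\{\frac{2z^2W^\nu(t)}{\nu},\ |z|\,t\Big\}.
\]
\end{enumerate}
\end{thm}

\subsection{Comments on the scope of the results}
At each fixed time the increments of $h_t$ are those of a simple random walk. Hence, after linear interpolation, the convergence in Theorem \ref{thm:main} is locally uniform in $u$, jointly at finitely many times. In particular, one may condition $\fh^\eps(0,\cdot)$ on any Brownian continuity set of positive probability. An example is the event of staying close, on a compact interval, to a given continuous profile vanishing at $0$.

We work at density $1/2$, which is the setting of (K1) and (K2). We do not treat deterministic initial data, reservoirs, or irregular kernels with infinite variance. Nor do we obtain the occupation time asymptotics conjectured in \cite{BGS}, which call for a local version of Corollary \ref{cor} ii).

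\section{Proof of Theorem \ref{thm:main} for monotone kernels}\label{sec:proof}

\subsection{Heuristics for the threshold}
This subsection is not used in the proofs. At time $t$ the KPZ correlation length is $t^{2/3}$. On this length, jumps with tail exponent $\gamma<2$ act like a viscosity of order $t^{2(2-\gamma)/3}$. On the other hand, ASEP with viscosity $\nu$ still has KPZ fluctuations at time $t$ as long as $\nu\ll t^{1/3}$. We can therefore choose a viscosity which dominates the long jumps, and yet is invisible in the limit, exactly when $\gamma>3/2$.

\subsection{The periodic system and an interpolation formula}\label{sec:ring}
We first work on a large ring. Let $\cH_N\subset\cH$ consist of the heights for which $\eta$ is $N$-periodic. On $\cH_N$, the map $\sigma^{a,b}$ performs the exchange in every period, and the sum in \eqref{eq:gen} runs over $1\le x\le N$.

The kernel $p$ is replaced by $p_N$. This is obtained by deleting the jumps with $|z|>N/4$, and then adding mass at $1$ or at $-1$ so as to restore the mean. The added mass tends to zero, and $p_N$ is monotone if $p$ is. By Lemma \ref{lem:ring}, it is enough to prove Theorem \ref{thm:comp} on the ring; the term $R^\nu(t)$ passes to the limit by dominated convergence. Until the end of Subsection \ref{sec:comp} we write $p$ for $p_N$.

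If a function on $\cH_N$ is invariant under $h\mapsto h+2$, we denote by $E$ its average over the $2^N$ periodic configurations. This average is invariant under all exchanges. For $1\le\ell\le N/4$ let
\begin{align*}
\cD_\ell(f)&=\sum_{x=1}^NE\Big[\eta(x)\big(1-\eta(x+\ell)\big)\big|f(\sigma^{x,x+\ell}h)-f(h)\big|^2\Big]\\
&=\frac12\sum_{x=1}^NE\big|f(\sigma^{x,x+\ell}h)-f(h)\big|^2 .
\end{align*}
We use this only when the squared differences are invariant under $h\mapsto h+2$. The exchange $\sigma^{x,x+\ell}$ is a product of $2\ell-1$ nearest-neighbour exchanges, so Minkowski's inequality gives
\begin{equation}\label{eq:moving}
\cD_\ell(f)\le4\ell^2\,\cD_1(f).
\end{equation}

Consider now functions $U(h,h')$ of two heights such that $U(h+2,h'+2)=U(h,h')$. A superscript $(1)$ or $(2)$ indicates the variable on which an operator acts. For a linear combination $A$ of the $A_z$, set
\[
B(A,U)=E\big[(A^{(2)}U)(h,h)\big].
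\]
Writing $\sigma=\sigma^{x,x+\ell}$, we also set
\[
\cM_\ell(U)=\sum_{x=1}^NE\Big[\eta(x)\big(1-\eta(x+\ell)\big)\big\{U(h,h)-U(\sigma h,h)-U(h,\sigma h)+U(\sigma h,\sigma h)\big\}\Big].
\]
Use the change of variables $h\mapsto\sigma h$, together with the fact that $\sum_x\eta(x)(1-\eta(x+z))$ is even in $z$. This gives
\begin{equation}\label{eq:adjoint}
B(A_z,U)=E\big[(A^{(1)}_{-z}U)(h,h)\big],\qquad B(A_\ell+A_{-\ell},U)=-\cM_\ell(U).
\end{equation}
The first identity says that the time reversal of the stationary height process, seen modulo a global shift, has kernel $p^*(z)=p(-z)$.

We call $U$ \emph{supermodular} if, whenever $h\ge k$ and $h'\ge k'$,
\[
U(h,h')-U(k,h')-U(h,k')+U(k,k')\ge0 .
\]
For such $U$ we have $\cM_\ell(U)\ge0$. Since $p$ has mean one, $A_1-L_p=\sum_zp(z)(zA_1-A_z)$. Lemma \ref{lem:three} therefore gives the estimate on which the whole argument rests:
\begin{equation}\label{eq:sign}
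0\le B(A_1-L_p,U)\le\sum_zp(z)\,\cM_{|z|}(U)\qquad\text{for supermodular }U.
\end{equation}

\begin{lem}\label{lem:interp}
Let $p$, $\Phi$ and the points $(t_j,x_j)$ be as in Theorem \ref{thm:comp} i), and let $\nu\ge0$. For $s\in(0,t_n)$ different from all the $t_j$, define
\[
U_s(h,h')=\EE\,\Phi\Big(\big(h^*_{s-t_j}(x_j)+\tfrac{t_j}2\big)_{t_j<s},\ \big(h'_{t_j-s}(x_j)+\tfrac{t_j}2\big)_{t_j>s}\Big).
\]
Here $h^*_\cdot$ and $h'_\cdot$ are independent processes with generators $L_{p^*}$ and $L^\nu$, started from $h$ and $h'$. Then $U_s$ is supermodular and
\begin{equation}\label{eq:interp}
\EE_p\Phi-\EE^\nu\Phi=\int_0^{t_n}\Big\{\nu\,\cM_1(U_s)-B(A_1-L_p,U_s)\Big\}\,ds .
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi(s)$ be the expectation of $\Phi$ for the process which starts from the product law, uses $L_p$ up to time $s$, and uses $L^\nu$ afterwards. The function $\varphi$ is continuous, with $\varphi(0)=\EE^\nu\Phi$ and $\varphi(t_n)=\EE_p\Phi$.

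Conditioning on the configuration at time $s$ and reversing the past, we get $\varphi(s)=E[U_s(h,h)]$. Between two consecutive $t_j$, the backward equations give
\[
\partial_sU_s=\big(L_{p^*}^{(1)}-(L^\nu)^{(2)}\big)U_s .
\]
There is no integrability issue, since the jump rates are bounded and $\Phi$ grows at most quadratically. By \eqref{eq:adjoint}, $\varphi'(s)=B(L_p-L^\nu,U_s)$, and this is the integrand in \eqref{eq:interp}.

Let $h\ge k$ and $h'\ge k'$. The kernels of $L_{p^*}$ and $L^\nu$ are both monotone. By Lemma \ref{lem:order}, we can couple the $L_{p^*}$-processes started from $h$ and $k$ so that they stay ordered. Independently, we do the same for the $L^\nu$-processes started from $h'$ and $k'$. In each realization, the mixed difference of $\Phi$ is a sum of integrals of $\partial_i\partial_j\Phi$, with $t_i<s<t_j$, multiplied by non-negative increments. It is therefore non-negative.
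\end{proof}

\subsection{Energy estimates}

\begin{lem}\label{lem:energy}
Let $q$ be a monotone kernel of range at most $N/4$, with any mean. Fix a site $y$, and let $u_s(h)$ be the expectation of $h_s(y)$ for the process with kernel $q$ started from $h$. Then
\[
\int_0^t\sum_zq(z)\,\cD_{|z|}(u_s)\,ds\le W_q(t),\qquad\text{and}\qquad\cD_\ell(u_s)\le\ell\quad\text{for }1\le\ell\le N/4.
\]
\end{lem}

\begin{proof}
Under $\EE_q$, the process $u_{t-s}(h_s)$, $0\le s\le t$, is a martingale. By stationarity, the integral in the statement is its expected quadratic variation. This equals $\EE_q\Var(h_t(y)\mid h_0)$, which is at most $\Var_q(h_t(y)-h_0(y))=W_q(t)$.

The function $u_s$ is increasing by Lemma \ref{lem:order}, and $u_s(h+2)=u_s(h)+2$. A jump to the right turns $h$ into a height between $h-2$ and $h$. It therefore decreases $u_s$ by an amount in $[0,2]$, and so
\[
\cD_\ell(u_s)\le-2E[A_\ell u_s].
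\]
The function $u_s(h)-h(0)$ depends only on $\eta$, whose law is invariant for $A_\ell$. Hence we may replace $u_s$ by $h\mapsto h(0)$ on the right-hand side. There are $\ell$ jumps of length $\ell$ across the bond $(0,1)$. Each is allowed with probability $1/4$ and lowers $h(0)$ by $2$. Thus $-E[A_\ell u_s]=\ell/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}\label{sec:comp}
Item i) follows from \eqref{eq:interp} with $\nu=0$ and the lower bound in \eqref{eq:sign}.

For item ii), take $\Phi(v_0,v_1)=-\Psi(v_1-v_0)$, at the points $(0,0)$ and $(t,x)$. The first inequality is then a case of item i). For the second one, we discard the non-negative term $\nu\cM_1(U_s)$ in \eqref{eq:interp} and use the upper bound in \eqref{eq:sign}. This gives
\[
\EE_p\Psi\big(\bar h_t(x)\big)-\EE^\nu\Psi\big(\bar h_t(x)\big)\le\int_0^t\sum_zp(z)\,\cM_{|z|}(U_s)\,ds .
\]
Let $u^*_s$ be the function of Lemma \ref{lem:energy} for the kernel $p^*$ and the site $0$. Let $u_s$ be the one for the kernel of $L^\nu$ and the site $x$. We have $0\le\partial_0\partial_1\Phi\le K$, and the two couplings in the proof of Lemma \ref{lem:interp} are independent. Hence, for $h\ge k$,
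\[
U_s(h,h)-U_s(k,h)-U_s(h,k)+U_s(k,k)\le K\big(u^*_s(h)-u^*_s(k)\big)\big(u_{t-s}(h)-u_{t-s}(k)\big).
\]
By the Cauchy--Schwarz inequality,
\[
\int_0^t\sum_zp(z)\cM_{|z|}(U_s)\,ds\le K\Big(\int_0^t\sum_zp(z)\cD_{|z|}(u^*_s)\,ds\Big)^{1/2}\Big(\int_0^t\sum_zp(z)\cD_{|z|}(u_s)\,ds\Big)^{1/2}.
\]
By Lemma \ref{lem:energy} and time reversal, the first integral on the right is at most $W_{p^*}(t)=W_p(t)$. The same lemma gives $\int_0^t\cD_1(u_s)\,ds\le W^\nu(t)/(2\nu)$ and $\cD_\ell(u_s)\le\ell$. Together with \eqref{eq:moving}, this yields
\[
\int_0^t\cD_\ell(u_s)\,ds\le\min\big\{2\ell^2W^\nu(t)/\nu,\ \ell t\big\}.
\]
So the second integral is at most $R^\nu(t)$. \qed

\subsection{Conclusion}\label{sec:concl}
We return to $\ZZ$. Let $p$ be monotone and satisfy \eqref{eq:tail}.

\emph{Step 1: the error term.} Summation by parts in \eqref{eq:tail} gives
\[
\sum_{|z|\le\ell}z^2p(z)=o(\ell^{1/2}),\qquad\sum_{|z|>\ell}|z|p(z)=o(\ell^{-1/2}).
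\]
Fix $t>0$ and $\delta>0$ with $c_0\delta^3\le2t$. Put $\tau=2\eps^{-3/2}t$ and $\nu=\delta\eps^{-1/2}$. For small $\eps$, (K4) gives $W^\nu(\tau)\le C(2t)^{2/3}\eps^{-1}$. Splitting the sum which defines $R^\nu$ at $|z|=1/\eps$, we obtain
\[
R^\nu(\tau)\le C_{t,\delta}\Big(\eps^{-1/2}\sum_{|z|\le1/\eps}z^2p(z)+\eps^{-3/2}\sum_{|z|>1/\eps}|z|p(z)\Big)=o(\eps^{-1}).
\]
Theorem \ref{thm:comp} ii), with $\Psi(v)=v^2$ and $x=0$, reads $W_p\le W^\nu+2\sqrt{W_pR^\nu}$. Therefore
\begin{equation}\label{eq:var}
\sqrt{W_p(\tau)}\le\sqrt{W^\nu(\tau)}+2\sqrt{R^\nu(\tau)}=O(\eps^{-1/2}).
\end{equation}

\emph{Step 2: one point.} From now on $\Psi(v)=\sqrt{1+v^2}$, so that $0<\Psi''\le1$. We apply Theorem \ref{thm:comp} ii) to $v\mapsto\Psi(\eps^{1/2}v)$, for which $K=\eps$. By Step 1, as $\eps\to0$,
\begin{equation}\label{eq:sandwich}
\EE^0\Psi\big(\fh^\eps(t,u)\big)\le\EE_p\Psi\big(\fh^\eps(t,u)\big)\le\EE^\nu\Psi\big(\fh^\eps(t,u)\big)+o(1).
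\end{equation}
By (K4) and the stationarity of the increments,
\[
\limsup_{\eps\to0}\EE^\nu\big[\fh^\eps(t,u)^2\big]\le C'\big(t^{2/3}+|u|\big),
\]
with $C'$ independent of $\delta$. By (K2) and Fatou's lemma, the same bound holds for $\fh_\delta(t,u)$. Since $\Psi$ grows linearly, these bounds provide uniform integrability in (K2) and in (K3). Thus the right-hand side of \eqref{eq:sandwich} tends to $\EE\Psi(\fh(t,u))$ when first $\eps\to0$ and then $\delta\to0$.

By (K1) and Fatou's lemma, the lower limit of the left-hand side of \eqref{eq:sandwich} is at least $\EE\Psi(\fh(t,u))$. The first two terms of \eqref{eq:sandwich} do not depend on $\delta$. We conclude that
\begin{equation}\label{eq:onepoint}
\lim_{\eps\to0}\Big\{\EE_p\Psi\big(\fh^\eps(t,u)\big)-\EE^0\Psi\big(\fh^\eps(t,u)\big)\Big\}=0 .
\end{equation}
For $t=0$ the difference vanishes identically.

\emph{Step 3: several points.} Let $0=t_0\le t_1\le\dots\le t_n$, let $u_0=0$, and let $u_1,\dots,u_n\in\RR$. Put $V_j=\fh^\eps(t_j,u_j)$, so that $V_0=0$. Take $\phi\in C_c^2(\RR^n)$ and consider
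\[
\Phi_\pm(v)=\pm\phi(v_1-v_0,\dots,v_n-v_0)-C_\phi\sum_{i<j}\Psi(v_j-v_i).
\]
On the support of the first term all the differences $v_j-v_i$ are bounded, so $\Psi''(v_j-v_i)$ is bounded from below there. Hence, for $C_\phi$ large, both $\Phi_+$ and $\Phi_-$ satisfy the assumptions of Theorem \ref{thm:comp} i). So do their rescalings by $\eps^{1/2}$. It follows that
\[
\big|\EE_p\phi(V_1,\dots,V_n)-\EE^0\phi(V_1,\dots,V_n)\big|\le C_\phi\sum_{i<j}\Big\{\EE_p\Psi(V_j-V_i)-\EE^0\Psi(V_j-V_i)\Big\}.
\]
By stationarity in space and time, $V_j-V_i$ has the law of $\fh^\eps(t_j-t_i,u_j-u_i)$, up to a rounding error of at most $\eps^{1/2}$. So the right-hand side tends to zero by \eqref{eq:onepoint}. In view of (K1), this proves the convergence in Theorem \ref{thm:main} for monotone kernels.

\section{General kernels and necessity of the tail condition}\label{sec:general}

\subsection{Convergence for regular kernels}
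Let $p$ be regular and satisfy \eqref{eq:tail}. For $q:\ZZ\setminus\{0\}\to\mathbb C$ write $\|q\|=\sum_zz^2|q(z)|$. We say that $q$ is \emph{centred} if $\sum_zzq(z)=0$.

Let $p^\circ$ be a monotone kernel with $\|p-p^\circ\|<\infty$. We add $2^{-|z|}$ to $p^\circ(z)$ for $z\ne0$, and then some mass at $1$ or $-1$. In this way we may assume that $p^\circ$ has mean one, is positive, and is strictly decreasing in $|z|$ on each half-line. It satisfies \eqref{eq:tail}, because $p$ does. The differences $q=p-p^\circ$ and $q_N=p_N-p^\circ_N$ are centred, and $\|q_N-q\|\to0$.

Fix points $(t_j,u_j)$ as in Step 3 above and numbers $a_1,\dots,a_n\in\RR$. Put $a_0=-\sum_{j\ge1}a_j$ and $\tau_j=2\eps^{-3/2}t_j$. Let $\chi=\EE\exp\big(i\sum_ja_j\fh(t_j,u_j)\big)$. We must show that the corresponding characteristic function of $\fh^\eps$ tends to $\chi$.

For $a\in\RR$, let $\mathcal V_a$ be the space of functions $f:\cH_N\to\mathbb C$ with $f(h+2)=e^{2ia}f(h)$. It is a finite-dimensional Hilbert space for $\langle g,f\rangle=E[\bar gf]$, and it is preserved by each $A_z$. Let $M_j$ be the multiplication by
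\[
\exp\Big(ia_j\eps^{1/2}\big[h(\lfloor2u_j/\eps\rfloor)+\tau_j/2\big]\Big).
\]
This is an isometry from $\mathcal V_a$ onto $\mathcal V_{a+a_j\eps^{1/2}}$. For a centred complex $q'$ of range at most $N/4$, define
\[
\chi^\eps_N(q')=E\Big[M_0\,e^{(\tau_1-\tau_0)\mathcal L}M_1\cdots e^{(\tau_n-\tau_{n-1})\mathcal L}M_n1\Big],\qquad\mathcal L=L_{p^\circ_N}+L_{q'}.
\]
This is an entire function of $q'$. When $p^\circ_N+q'$ is a kernel, it is the characteristic function of $(\fh^\eps(t_j,u_j))_j$ for the periodic process with that kernel.

By Lemma \ref{lem:sector} ii), there is $r>0$ such that, for all large $N$, all $\theta\in[0,1]$ and all $f\in\mathcal V_a$,
\[
\operatorname{Re}\big\langle f,\big((1-\theta)L_{p^\circ_N}+\theta L_{p_N}\big)f\big\rangle\le-2r\,\cD_1(f).
\]
By Lemma \ref{lem:sector} i), the operator $\mathcal L$ then generates a contraction semigroup on every $\mathcal V_a$ whenever $\|q'-\theta q_N\|\le r$. Consequently
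\begin{equation}\label{eq:bounded}
|\chi^\eps_N(q')|\le1\qquad\text{if }\|q'-\theta q_N\|\le r\text{ for some }\theta\in[0,1].
\end{equation}
The radius $r$ depends on neither $\eps$ nor $N$.

Let $0<\kappa<1/2$. Choose a real, centred, finitely supported $q'$ with $\|q'-q\|<\kappa r$. For large $N$ we also have $\|q'-q_N\|<\kappa r$. By \eqref{eq:bounded}, the functions $\theta\mapsto\chi^\eps_N(\theta q')$ are bounded by one on the connected open set
\[
\mathcal O=\big\{\theta\in\mathbb C:\ \operatorname{dist}(\theta,[0,1])<r/(2\|q'\|+1)\big\}.
\]
Since $p^\circ$ is strictly monotone, $p^\circ+\theta q'$ is a monotone kernel for all $\theta$ in some interval $[0,\theta_1]$ with $\theta_1>0$. It has mean one and satisfies \eqref{eq:tail}. For large $N$ its periodic approximation is $p^\circ_N+\theta q'$. Thus Lemma \ref{lem:ring} and Section \ref{sec:proof} give
\[
\lim_{\eps\to0}\lim_{N\to\infty}\chi^\eps_N(\theta q')=\chi\qquad\text{for }\theta\in[0,\theta_1].
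\]
We apply Vitali's theorem twice, first as $N\to\infty$ and then as $\eps\to0$. This extends the identity to all $\theta\in\mathcal O$, and in particular to $\theta=1$.

Finally, by \eqref{eq:bounded}, the function $\zeta\mapsto\chi_N^\eps(q_N+\zeta(q'-q_N))$ is bounded by one on the disc $|\zeta|\le1/\kappa$. The Schwarz lemma gives $|\chi^\eps_N(q')-\chi^\eps_N(q_N)|\le2\kappa$. Using Lemma \ref{lem:ring} once more, we obtain
\[
\limsup_{\eps\to0}\Big|\EE_p\exp\Big(i\sum_ja_j\fh^\eps(t_j,u_j)\Big)-\chi\Big|\le2\kappa .
\]
Since $\kappa$ is arbitrary, the first assertion of Theorem \ref{thm:main} is proved.

\subsection{The two-point function and proof of Corollary \ref{cor}}
Suppose that, for some kernel $p$, the finite-dimensional distributions of $\fh^\eps$ converge to those of $\fh$. Define the density field
\[
Y^\eps_t(\varphi)=\eps^{1/2}\sum_x\varphi(\eps x/2)\big(2\eta_{2\eps^{-3/2}t}(x)-1\big).
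\]
If $\varphi$ is a finite combination of indicators of intervals $(a,b]$, then $Y^\eps_t(\varphi)$ is a linear combination of increments of $\fh^\eps(t,\cdot)$. Its fourth moment is bounded, by stationarity. So covariances of such variables converge, and the limit is the same as for TASEP. Approximation by step functions then gives, for $\varphi,\psi\in C_c(\RR)$,
\begin{equation}\label{eq:twopoint}
\lim_{\eps\to0}\Big\{\EE_p\big[Y^\eps_t(\varphi)Y^\eps_0(\psi)\big]-\EE^0\big[Y^\eps_t(\varphi)Y^\eps_0(\psi)\big]\Big\}=0 .
\end{equation}

By \eqref{eq:second}, each covariance in \eqref{eq:twopoint} equals, up to $o(1)$, the expectation of
\[
2\int\psi(u)\,\varphi\big(u+\tfrac\eps2X_{2\eps^{-3/2}t}\big)\,du .
\]
These convolutions span a dense subspace of $C_0(\RR)$. Hence item ii) of Corollary \ref{cor} follows from (K5). Item i) is the convergence of $\fh^\eps(1,0)$. In item iii), the upper bound is \eqref{eq:var}, and the lower bound follows from item i) and Fatou's lemma.

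\subsection{Necessity of \eqref{eq:tail}}
We keep the assumption of the previous subsection. Fix a non-zero $\varphi\in C^1_c((0,1/2))$. Let $f=\sum_xf_x(2\eta(x)-1)$, where $f_x$ is proportional to $\varphi(\eps x/2)$ and $\sum_xf_x^2=1$. Put
\[
d(\tau)=1-\EE_p\big[f(\eta_\tau)f(\eta_0)\big].
\]
By \eqref{eq:second}, the same quantity for TASEP equals $\frac12\EE^0\sum_x(f_x-f_{x+X_\tau})^2$, which is at most $C\eps^2\EE^0[X_\tau^2]$. So \eqref{eq:twopoint} and (K5) give, for every $t>0$,
\begin{equation}\label{eq:dsmall}
\limsup_{\eps\to0}d(2\eps^{-3/2}t)\le Ct^{4/3}.
\end{equation}

We now bound $d$ from below, working on the ring, with $\|\cdot\|_2$ the norm of $L^2(E)$. Let $g=e^{sL_{p_N}}f$, and let $g_x$ be its coefficient on $2\eta(x)-1$ in the Walsh basis. Exchanges preserve the degree of Walsh monomials, so
\[
\cD_\ell(g)\ge\sum_x(g_x-g_{x+\ell})^2 .
\]
For $1/\eps\le\ell\le N/4$ we have $\sum_x(f_x-f_{x+\ell})^2=2$, because the two supports are disjoint. Moreover $\|g-f\|_2^2\le2d(s)$. By the triangle inequality,
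\[
\cD_\ell(g)\ge2\big(1-2\sqrt{d(s)}\big)_+^2 .
\]
On the other hand,
\[
2d(\tau)\ge1-\big(1-d(\tau)\big)^2\ge1-\big\|e^{\tau L_{p_N}}f\big\|_2^2=\int_0^\tau\sum_zp_N(z)\,\cD_{|z|}\big(e^{sL_{p_N}}f\big)\,ds .
\]
We combine these two bounds and let $N\to\infty$, using Lemma \ref{lem:ring}. With $\tau=2\eps^{-3/2}t$ we find
\[
d(2\eps^{-3/2}t)\ge2\eps^{-3/2}\sum_{|z|\ge1/\eps}p(z)\int_0^t\Big(1-2\sqrt{d(2\eps^{-3/2}s)}\Big)_+^2ds .
\]
By \eqref{eq:dsmall} and Fatou's lemma, the lower limit of the integral is at least $t/2$ when $t$ is small. Hence
\[
\limsup_{\eps\to0}\ \eps^{-3/2}\sum_{|z|\ge1/\eps}p(z)\le Ct^{1/3}.
\]
Letting $t\to0$ gives \eqref{eq:tail}. This completes the proof of Theorem \ref{thm:main}.

\section{Technical lemmas}\label{sec:tech}

\subsection{Periodic approximation}

\begin{lem}\label{lem:ring}
For any kernel $p$, the finite-dimensional distributions of the stationary periodic height process with kernel $p_N$ converge, with all their moments, to those of the process on $\ZZ$ with kernel $p$.
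\end{lem}

\begin{proof}
Attach to each ordered pair $(a,b)$ a Poisson process of arrows with rate $p(b-a)$. The number of arrows which cross a given bond during $[0,T]$ is Poisson with mean $T\sum_z|z|p(z)<\infty$. By ergodicity there are almost surely bonds crossed by no arrow, arbitrarily far away on both sides. They cut $\ZZ$ into finite blocks which do not interact up to time $T$, and this constructs the process.

Let $I$ be a finite random interval, delimited by two such bonds, which contains the origin and the observed sites. Build the periodic process from the same initial variables, and the same arrows of length at most $N/4$, inside $(-N/2,N/2]$. The arrows which wrap around the ring, and those due to the added mass, are sampled independently. With probability tending to one, $I\subset[-N/8,N/8]$ and none of these further arrows meets $I$. The two height processes then agree on $I$.

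Finally, $|h_t(x)|$ is at most $|x|$ plus twice a Poisson variable whose mean is bounded in $N$. This gives the convergence of moments.
\end{proof}

\subsection{Preservation of the order of heights}
The next coupling is elementary and may well be known. It differs from the basic coupling, which does not preserve the order of heights.

\begin{lem}\label{lem:order}
Let $q$ be a monotone kernel of range at most $N/4$, and let $k\le h$ in $\cH_N$. The processes with kernel $q$ started from $k$ and from $h$ can be coupled so that $k_t\le h_t$ for all $t$.
\end{lem}

\begin{proof}
Let $\Lambda=2N\sum_zq(z)$. The process is the discrete chain with transition operator $I+L_q/\Lambda$, run at rate $\Lambda$, so it suffices to couple one step of this chain. Each copy moves with probability at most $1/2$. Hence joint moves and separate moves can be assigned freely.

Since $k\le h$ on all of $\ZZ$, the two heights have the same number of particles per period. If the ring is empty or full, nothing moves. Otherwise, if $k\ne h$, then $h$ has a local maximum $x$ with $h(x)>k(x)$. This is clear when $h>k$ everywhere. In the remaining case, take a maximal interval on which $h>k$: the height $h$ enters it with an up step and leaves it with a down step. Lowering $h$ by $2$ at $x$ keeps it above $k$. Thus $h$ and $k$ are joined by a decreasing chain of such flips. By composing couplings along this chain, we may assume that $h$ has a particle at $x$ and a hole at $x+1$, and that $k=\sigma^{x,x+1}h$.

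There are three kinds of jumps.
\begin{itemize}
\item Jumps which involve neither $x$ nor $x+1$ are made together. They do not change $h-k$.
\item The jump $x\to x+1$ of $h$ and the jump $x+1\to x$ of $k$ are made separately. Each of them makes the two copies equal.
\item Let $y\notin\{x,x+1\}$. Each copy has exactly one possible jump between $y$ and $\{x,x+1\}$, and these two jumps lead to the same height function. If $y$ is empty, their rates are $q(y-x)$ for $h$ and $q(y-x-1)$ for $k$. If $y$ is occupied, their rates are $q(x+1-y)$ for $h$ and $q(x-y)$ for $k$. We make them together at the smaller rate, and let one copy jump alone at the excess rate.
\end{itemize}
In the last case both jumps go in the same direction. If they go to the right, the jump of $k$ is the shorter one. If they go to the left, the jump of $h$ is the shorter one. Since $q$ is monotone, the excess rate belongs either to a right jump of $k$, which lowers $k$, or to a left jump of $h$, which raises $h$. The order is preserved in all cases.
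\end{proof}

\subsection{An identity on three sites}
We use the notation of Subsection \ref{sec:ring}. Let $j\ge1$ with $j+1\le N/4$. For $1\le x\le N$, put $(a,b,c)=(x,x+j,x+j+1)$. Let $G_x$ be the event that $\eta(a)=1$ and $\eta(c)=0$. On $G_x$ define $h^1\ge h^2\ge h^3$ by
\[
h^1=h,\qquad h^2=\begin{cases}\sigma^{a,b}h&\text{if }\eta(b)=0,\\ \sigma^{b,c}h&\text{if }\eta(b)=1,\end{cases}\qquad h^3=\sigma^{a,c}h .
\]

\begin{lem}\label{lem:three}
For every $U$ with $U(h+2,h'+2)=U(h,h')$,
\begin{equation}\label{eq:three}
B(A_j+A_1-A_{j+1},U)=\sum_{x=1}^NE\Big[\mathbf 1_{G_x}\big\{U(h^1,h^2)-U(h^2,h^2)-U(h^1,h^3)+U(h^2,h^3)\big\}\Big].
\end{equation}
If $U$ is supermodular, then for $1\le|z|\le N/4$,
\[
0\le B(zA_1-A_z,U)\le\cM_{|z|}(U).
\]
\end{lem}

\begin{proof}
Group together the jump $a\to b$ of $A_j$, the jump $b\to c$ of $A_1$, and the jump $a\to c$ of $A_{j+1}$. Fix the configuration outside $\{a,b,c\}$ and the number of particles in this set. If that number is $0$ or $3$, nothing moves. If it is $1$ or $2$, there are three configurations $h^1,h^2,h^3$, and they have equal weight. In both cases the two shorter jumps are the transitions $h^1\to h^2$ and $h^2\to h^3$, and the long jump is $h^1\to h^3$. Their total contribution is
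\[
\big[U(h^1,h^2)-U(h^1,h^1)\big]+\big[U(h^2,h^3)-U(h^2,h^2)\big]-\big[U(h^1,h^3)-U(h^1,h^1)\big].
\]
This proves \eqref{eq:three}.

Let $U$ be supermodular. Then the right-hand side of \eqref{eq:three} is non-negative. Summing over $1\le j<\ell$, we get $B(\ell A_1-A_\ell,U)\ge0$.

The function $U^T(h,h')=U(h',h)$ is also supermodular, and $B(A_{-z},U)=B(A_z,U^T)$ by \eqref{eq:adjoint}. Therefore
\begin{equation}\label{eq:left}
B(-\ell A_1-A_{-\ell},U)=B(\ell A_1-A_\ell,U^T)+\ell\,\cM_1(U)\ge0 .
\end{equation}
This proves the lower bound for $z=\ell$ and for $z=-\ell$. These two non-negative quantities add up to $-B(A_\ell+A_{-\ell},U)=\cM_\ell(U)$, which gives the upper bound.
\end{proof}

\subsection{Sector and coercivity estimates}
The first item below is a quantitative form of the sector condition of \cite{V}, adapted to the spaces $\mathcal V_a$.

\begin{lem}\label{lem:sector}
Let $a\in\RR$ and $f,g\in\mathcal V_a$.
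\begin{enumerate}
\item[i)] If $q$ is complex, centred and of range at most $N/4$, then
\[
|\langle g,L_qf\rangle|\le2\|q\|\sqrt{\cD_1(g)\cD_1(f)}.
\]
\item[ii)] If the support of the kernel $p$ generates $\ZZ$, there is $c_p>0$, depending only on $p$, such that $\operatorname{Re}\langle f,L_{p_N}f\rangle\le-c_p\cD_1(f)$ for all large $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $U(h,h')=\overline{g(h)}f(h')$, so that $B(A,U)=\langle g,Af\rangle$. The expression in braces in \eqref{eq:three} factorizes as
\[
\overline{\big(g(h^1)-g(h^2)\big)}\,\big(f(h^2)-f(h^3)\big).
\]
One of these differences corresponds to a jump of length $j$, and the other to a jump of length $1$. We treat the cases $\eta(b)=0$ and $\eta(b)=1$ separately. By the Cauchy--Schwarz inequality and \eqref{eq:moving},
\begin{align*}
|B(A_j+A_1-A_{j+1},U)|&\le\sqrt{\cD_j(g)\cD_1(f)}+\sqrt{\cD_1(g)\cD_j(f)}\\
&\le4j\sqrt{\cD_1(g)\cD_1(f)}.
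\end{align*}
The same bound holds for $U^T$, and $|\cM_1(U)|\le\sqrt{\cD_1(g)\cD_1(f)}$. Summing over $j<|z|$, and using the equality in \eqref{eq:left} when $z<0$, we obtain
\[
|\langle g,(zA_1-A_z)f\rangle|\le2z^2\sqrt{\cD_1(g)\cD_1(f)}.
\]
Since $q$ is centred, $L_q=-\sum_zq(z)(zA_1-A_z)$, and item i) follows.

For item ii), \eqref{eq:adjoint} gives
\[
\operatorname{Re}\langle f,L_{p_N}f\rangle=-\frac12\sum_zp_N(z)\cD_{|z|}(f).
\]
Choose a self-avoiding path $0=y_0,\dots,y_m=1$ in which each step, or its opposite, belongs to the support of $p$. For large $N$, the exchange $\sigma^{x,x+1}$ is a product of $2m-1$ exchanges $\sigma^{x+y_{i-1},x+y_i}$, each of which is used at most twice. By Minkowski's inequality,
\[
\cD_1(f)^{1/2}\le2\sum_{i=1}^m\cD_{|y_i-y_{i-1}|}(f)^{1/2}.
\]
For large $N$ we have $p_N\ge p$ on the finitely many jumps involved, and item ii) follows.
\end{proof}

\end{document}
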